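# Vector bundles on varying curves and $p$-adic representations

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

In [DW2], Deninger and Werner attached representations of the fundamental group to a class of vector bundles on a $p$-adic curve $X$. For line bundles on a curve with good reduction this gives the homomorphism
$$\alpha:\mathrm{Pic}^0_X(\mathbb C_p)\longrightarrow \mathrm{Hom}_c(\pi_1(X),\mathbb C_p^*)$$
studied in [DW1]. Its image consists of the characters whose logarithm lies in the Hodge–Tate subspace $H^1(X,\mathcal O)\otimes\mathbb C_p$. Over $\mathbb C$, the representations in the Narasimhan–Seshadri correspondence are the unitary ones, whatever the complex structure of $X$. Finding a $p$-adic substitute for unitarity is a basic problem of the theory, see [DK].

In this paper we fix the representation and let the curve vary. Let $g\ge2$, and let $\Pi$ be the profinite completion of
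$$\pi=\langle a_1,b_1,\dots,a_g,b_g\mid \textstyle\prod[a_i,b_i]=1\rangle .$$
Let $\Sigma\subset\Pi$ be the compact set of *simple loops*, that is, the union of the $\mathrm{Aut}(\Pi)$-orbits of $a_1$ and of $\prod_{i\le h}[a_i,b_i]$ for $0<h<g$. Call a continuous representation $\rho:\Pi\to\mathrm{SL}_2(\mathbb C_p)$ *general* if no element of $\rho(\Sigma)$ has a root of unity as an eigenvalue. The general representations form an open dense set (Proposition 3). Our main result is Theorem 13:

*Every general representation $\Pi\to\mathrm{SL}_2(\mathbb C_p)$ with pro-$p$ image comes from a vector bundle on some smooth projective curve of genus $g$.*

No smallness is assumed. The curve is defined over a complete algebraically closed extension of $\mathbb C_p$. The representations coming from curves over $\overline{\mathbb Q}_p$ are already dense among all those with pro-$p$ image (Corollary 14). Thus, unlike unitary representations, they satisfy no proper closed condition which is independent of the curve.

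Section 4 contains two companion results.

* Every continuous character $\Pi\to\mathbb C_p^*$ comes from a line bundle on some curve with good reduction (Theorem 8).
* Every general representation into $\mathrm{SL}_2(\mathbb C_p)$, with arbitrary image, has nilpotent Higgs field on some smooth curve (Theorem 9).

We do not know whether the pro-$p$ hypothesis in Theorem 13 can be removed, or whether the curve can be chosen over $\mathbb C_p$. For $\mathrm{GL}_2$ and $\mathrm{SL}_3$ there are obstructions. The Hodge–Tate subspace is isotropic, so a representation containing $\chi_1\oplus\chi_2$ with $\log\chi_1\cup\log\chi_2\neq0$ comes from a vector bundle on no curve.

The proofs take place on an infinite tower over $\overline{\mathcal M}_g$, constructed in section 3. The vanishing of the Higgs field looks overdetermined there. In section 5 we use the residue theorem to reduce it locally to $3g-3$ equations, so that the solutions have a cohomology class. This class is constant on the general representations with pro-$p$ image. Degenerating to the tangent cone at the trivial representation identifies it with the non-zero Hodge class $\lambda_g\lambda_{g-1}\lambda_{g-2}$.

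The work on the image of Faltings' correspondence [Fa] in [Xu2], [DK] and [XZ] keeps the curve fixed. Closest to this paper is [XZ], where Xu and Zhu start from a nilpotent Higgs bundle of rank two and find a representation. The complex models for our statements are Haupt's theorem on periods [Ha], the monodromy theorem of Gallo, Kapovich and Marden [GKM], and Ghys' question on $\mathfrak{sl}_2$-systems, see [CDHL]. Our main tools are Scholze's Hodge–Tate period map [Sch1], in the form given by Pilloni and Stroh [PS], and the canonical Higgs field of Rodríguez Camargo, Heuer and Xu [RC], [He2], [HX].

## 2 Representations and their Higgs fields

Put $N=3g-3$. The letter $C$ denotes a complete algebraically closed extension of $\mathbb C_p$, and geometric points have values in some $\mathrm{Spa}(C,\mathcal O_C)$. We omit Tate twists. Varieties and rigid spaces are viewed as diamonds [Sch2] when necessary.

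Let $Y\to S$ be a smooth relative curve over a perfectoid space over $\mathbb C_p$. By [HX, §3], every vector bundle $V$ on the site $Y_v$ has a canonical Higgs field
$$\theta_V\in H^0(Y_v,\mathrm{End}\,V\otimes\omega_{Y/S}).$$
It is compatible with morphisms of bundles, with tensor operations and with pullback along morphisms of such families. By descent it is defined for any diamond $S$. For $S=\mathrm{Spa}\,C$ we use the following facts from [He1] and [He2].

**(a)** Locally on the pro-étale site, $(V,\theta_V)$ is isomorphic to the pullback of a Higgs bundle on an étale open of $Y$.

**(b)** We have $\theta_V=0$ if and only if $V$ comes from an analytic vector bundle.

**(c)** For an analytic bundle $E$, let $\mathrm{HT}:H^1(Y_v,E)\to H^0(Y,E\otimes\omega)$ be the edge map of the Hodge–Tate spectral sequence, with a suitable sign. Its kernel is $H^1(Y,E)$, and it is surjective because $H^2(Y,E)=0$. The extension of $E$ by $E$ with class $\eta$ has Higgs field $\left(\begin{smallmatrix}0&\mathrm{HT}(\eta)\\0&0\end{smallmatrix}\right)$. The line bundle attached to a character $\chi$ has Higgs field $\mathrm{HT}(\log\chi)$.

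A torsor $\tilde Y\to Y$ under a profinite group, together with a continuous representation $\rho$ of that group, defines a bundle $V_\rho$. We view its Higgs field $\theta_\rho$ as a matrix of differentials on $\tilde Y$. The group acts on this matrix by conjugation through $\rho$.

**(d)** If $X$ is a smooth projective curve, then $H^i_{\rm cont}(\pi_1(X),\rho)=H^i(X_v,V_\rho)$ for $i=0,1$. Indeed, the universal pro-finite-étale cover has $H^0(\mathcal O)=C$ and $H^1(\mathcal O)=0$.

**Definition 1** *A continuous representation $\rho$ of $\Pi$ comes from a vector bundle on a smooth projective curve $X$ over $C$ if $\theta_\rho=0$ for some isomorphism $\pi_1(X)\simeq\Pi$.*

By (b), $V_\rho$ is then an algebraic vector bundle. For curves over $\overline{\mathbb Q}_p$, the representation attached to this bundle in [DW2] is $\rho$, see [Xu1], [Xu2].

We next show that there are many general representations.

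**Lemma 2** *Let $Y$ be a connected smooth rigid space over $\mathbb C_p$ which is defined over a finite extension of $\mathbb Q_p$. Let $(f_\gamma)$ be a continuous family of non-zero analytic functions on $Y$, indexed by a compact space. Then the set $Y^\circ$ where no $f_\gamma$ vanishes is open and connected, and $Y^\circ(\mathbb C_p)$ is dense in $Y(\mathbb C_p)$.*

**Proof** Openness follows from compactness. On a closed polydisc in $Y$, scale each $f_\gamma$ to have norm one. By compactness, their reductions give only finitely many polynomials up to scalars. A point whose reduction avoids their zeros lies in $Y^\circ$. This proves density.

For connectedness we may therefore assume that $Y$ is affinoid. Every component of $Y^\circ$ has a $\overline{\mathbb Q}_p$-point. By [dJ, 6.1.1], two such points $y_0,y_m$ are joined by a chain of irreducible curves in $Y$, with junctions $y_1,\dots,y_{m-1}$. Let $\xi_1,\dots,\xi_r$ generate the tangent sheaf. For $s$ in a small polydisc, $\phi_s=\exp(\sum s_i\xi_i)$ is an automorphism of $Y$, and the maps $s\mapsto\phi_s(y_j)$ are submersive. The density argument gives arbitrarily small $s$ with all $\phi_s(y_j)\in Y^\circ$.

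On each translated curve no $f_\gamma$ vanishes identically, so the complement of $Y^\circ$ consists of classical points. Removing such points from the normalized Berkovich curve does not disconnect it. For small $s$, the points $\phi_s(y_0)$ and $\phi_s(y_m)$ lie in the components of $y_0$ and $y_m$. Hence these components agree. $\square$

Let $R=\mathrm{Hom}(\pi,\mathrm{SL}_2)$, a scheme over $\mathbb Z$. For $\bar\rho\in R(\overline{\mathbb F}_p)$, let $\mathfrak X(\bar\rho)$ be its tube over $\mathbb C_p$. On each affinoid of the tube the universal representation has finite image modulo every $p^n$, so it extends continuously to $\Pi$. Every continuous $\rho:\Pi\to\mathrm{SL}_2(\mathbb C_p)$ is conjugate to a point of some tube.

If the image is pro-$p$, we can take $\bar\rho=1$. To see this, make the reduction upper triangular and unipotent, and then conjugate by $\mathrm{diag}(d,1)$ with $|d|<1$ close to $1$.

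**Proposition 3** *The general representations form a connected smooth open subspace of $\mathfrak X(\bar\rho)$ whose $\mathbb C_p$-points are dense. They are irreducible.*

**Proof** A reducible representation sends $[a_1,b_1]$ to a unipotent matrix, so it is not general.

By Poincaré duality, the relation map $\mathrm{SL}_2^{2g}\to\mathrm{SL}_2$ is submersive at a point of $R$ unless that representation fixes a non-zero element of $\mathfrak{pgl}_2$. In any characteristic such an element has a one-dimensional stabilizer. The exceptional set in each fibre of $R$ therefore has dimension at most $2g+2\le 6g-6$. It follows that $R$ is a flat complete intersection with geometrically normal fibres of dimension $6g-3$.

Over the integers of any finite extension of $\mathbb Q_p$, the completed local rings of $R$ are thus normal. By [dJ, 7.3.5] the tubes are normal and geometrically connected. Hence their smooth loci are connected and dense.

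Let $m$ be the order of $\bar\rho(\pi)$, and put $f_\gamma(\rho)=\mathrm{tr}\big((\log\rho(\gamma^m))^2\big)$ for $\gamma\in\Sigma$. Then $\rho$ is general if and only if no $f_\gamma(\rho)$ vanishes. By Lemma 2 it remains to see that $f_\gamma\ne0$. Since $\mathrm{Aut}(\Pi)$ permutes the tubes by analytic isomorphisms, we may take for $\gamma$ one of the standard loops.

If $f_\gamma=0$, then $\mathrm{tr}\,\rho(\gamma)$ takes only countably many values on the tube. It is then constant on $R_{\mathbb C_p}$, which is irreducible [RBC]. The representations $a_1,b_g\mapsto A$ and $b_1,a_g\mapsto B$, with the other generators trivial, show that it is not constant. $\square$

**Lemma 4** *Let $X$ be a smooth projective curve over $C$ with an isomorphism $\pi_1(X)\simeq\Pi$, and let $\rho\in\mathfrak X(\bar\rho)(C)$ be irreducible. Let $\Delta$ be the divisor of a regular differential $\omega_0$ with simple zeros.*

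*i) If $\theta_\rho$ vanishes on $\Delta$, then $\theta_\rho=0$.*

*ii) If $\theta_\rho=0$, then the map $\rho'\mapsto\theta_{\rho'}|_\Delta\in\mathfrak{sl}_2(C)^{2g-2}$ has rank $N$ at $\rho$.*

Here we choose lifts of the points of $\Delta$ to the universal cover, and bases of their cotangent spaces.

**Proof** By (d), $V_\rho$ has no non-zero endomorphism of trace zero. In i), fact (a) shows that $\theta_\rho/\omega_0$ is an endomorphism of trace zero, so it vanishes.

For ii), let $\rho_z$ be an analytic family with $\rho_0=\rho$, and consider
$$\begin{pmatrix}\rho_0&(\rho_z-\rho_0)/z\\0&\rho_z\end{pmatrix}.$$
For $z\neq0$ this is the conjugate of $\rho_0\oplus\rho_z$ by $\left(\begin{smallmatrix}1&1/z\\0&1\end{smallmatrix}\right)$. Hence the upper right block of its Higgs field is $\theta_{\rho_z}/z$. Put $E=V_\rho$. Setting $z=0$ and using (c), we see that the derivative of $\rho'\mapsto\theta_{\rho'}$ is induced by
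$$H^1_{\rm cont}(\Pi,\mathrm{ad}\,\rho)=H^1(X_v,\mathrm{End}_0E)\xrightarrow{\ \mathrm{HT}\ }H^0(X,\mathrm{End}_0E\otimes\omega).$$
This map is surjective. Since $H^0(X,\mathrm{End}_0E)=0$, its target has dimension $N$ by Riemann–Roch and restricts injectively to $\Delta$. $\square$

## 3 A tower of stable curves

Let $\Pi'\subset\Pi$ be an open characteristic subgroup. Let $P$ be the quotient of $\Pi$ by the kernel of the pro-$p$ completion of $\Pi'$. Every representation in $\mathfrak X(\bar\rho)$ factors through $P$ if $\Pi'\subset\ker\bar\rho$. Write $P=\varprojlim P_n$ with finite characteristic quotients $P_n$ which surject onto $H_1(\pi,\mathbb Z/p^n)$, and with $P_0=1$.

Put $H=\mathrm{Hom}_c(\Pi,\mathbb C_p)$, with its symplectic cup product. We write $\mathbb E$ for the Hodge bundle of a family of stable curves, and $\lambda_i=c_i(\mathbb E)$.

**Proposition 5** *There is a tower $(M_n)_{n\ge0}$ of normal projective varieties over $\mathbb C_p$, defined over $\overline{\mathbb Q}$, in which $M_0$ is the quotient of each $M_n$ by a finite $p$-group. There is a stable curve $f:\mathcal C\to M_0$ whose classifying map to $\overline{\mathcal M}_g$ is surjective and generically finite. There are finitely many sections $x_i:U_i\to\mathcal C$ through the smooth locus, defined on Zariski open sets covering $M_0$.*

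*Put $M=\varprojlim M_n$ as a diamond, and let $M^\circ\subset M$ be the locus of smooth curves. Let $\mathcal C_i\to U_i$ be the open part of the smooth locus formed by the fibre components which meet $x_i$. These data can be chosen with the following properties.*

*i) A section of $\omega^{2}$ on a fibre $\mathcal C_b$ which vanishes at all $x_i(b)$ with $b\in U_i$ is zero.*

*ii) Each $\mathcal C_i\times_{M_0}M$ carries a $P$-torsor which is a limit of algebraic $P_n$-torsors.*

*iii) Over a geometric point $y$ of $M^\circ$, these torsors are all induced by one isomorphism $\pi_1(\mathcal C_y)\simeq\Pi$.*

*iv) Over a geometric point outside $M^\circ$, the local monodromy at each puncture of the fibre of $\mathcal C_i$ is generated by the image of an element of $\Sigma$.*

*v) The maps $\mathrm{HT}:H\otimes C\to H^0(\mathcal C_y,\omega)$ for $y\in M^\circ$ extend to a surjection $H\otimes\mathcal O_M\to\mathbb E$ with Lagrangian kernel $W$.*

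**Proof** We work over $\overline{\mathbb Q}$ and start with a normal projective variety finite over $\overline{\mathcal M}_g$. Sections as in i) exist étale locally, hence Zariski locally after a finite cover. After a further alteration, the Jacobian defines a morphism to a toroidal compactification of a Siegel variety of neat level prime to $p$.

Let $F$ be the function field of $M_0$. Identify the fundamental groups of the geometric generic fibre at the points $x_i$ with each other by paths, and then with $\Pi$. Each $x_i$ gives a homomorphism $\mathrm{Gal}_F\to\mathrm{Aut}(P)$. The target is virtually pro-$p$ [DDMS, 5.7], so after a finite cover all the images are pro-$p$. Let $M_n$ be the normalization of $M_0$ in the field cut out by the resulting actions on $P_n$. Over the smooth fibres of $\mathcal C_i\times_{M_0}M_n$ we obtain compatible $P_n$-torsors which are trivial along $x_i$.

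These torsors extend to all fibres. Indeed, over $\mathbb C$ the total space is locally the product of a disc with an open subset of the base. Hence the set of points near which the torsor is trivial is open and closed in each fibre. It contains $x_i$, and the fibres are connected. This gives ii).

Property iii) holds for each $P_n$ because the fundamental group is locally constant in smooth proper families in characteristic zero. Property iv) can be checked for each $P_n$ at complex points, where a loop around a puncture becomes a vanishing cycle on a nearby smooth fibre. Both properties pass to $P$ by compactness.

For v) we use [PS, §1]. On the normalized integral toroidal compactification of full level $p^n$, the Hodge–Tate maps extend to compatible maps $(\mathbb Z/p^n)^{2g}\to\mathbb E/p^n$. The cokernels of their linearizations are killed by a fixed power of $p$. Pulling back and passing to the limit gives the surjection. Its kernel is Lagrangian on $M^\circ$, hence everywhere by the following remark. $\square$

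**Remark** Every non-empty open subset of $M$ contains the preimage of a non-empty open subset of some $M_n$, so it meets $M^\circ$. Hence a section of a vector bundle which vanishes over $M^\circ$ is zero. The same holds on $\mathcal C_i\times_{M_0}M$.

Let $\mathrm{LG}$ be the Lagrangian Grassmannian of $H$, with universal quotient $Q$. Let $\pi_{\rm HT}:M\to\mathrm{LG}$ be the map defined by $W$. We take cohomology with coefficients in $\Lambda=\mathbb F_\ell$, where $\ell\ne p$ is a prime.

**Lemma 6** *i) The map $H^*(M_0,\Lambda)\to H^*(M,\Lambda)$ is injective, and $\pi_{\rm HT}^*c_i(Q)=\lambda_i$.*

*ii) Let $\mathcal F$ be a vector bundle of rank $N$ on $M_0$ with $\deg c_N(\mathcal F)\neq0$. Then every section of $\mathcal F$ over $M$ has a zero.*

**Proof** By [Sch2, 14.9] we have $H^*(M,\Lambda)=\varinjlim H^*(M_n,\Lambda)$. Since $\ell\neq p$, the cohomology of $M_0$ is the invariant part of that of $M_n$. The map $M\to M_0\times\mathrm{LG}$ lifts to the variety of isomorphisms $Q\simeq\mathbb E$, on which the Chern classes of these bundles agree. This proves i).

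A section without zeros lifts $M\to M_0$ to the complement of the zero section of $\mathcal F$, where $c_N(\mathcal F)$ vanishes. For $\ell$ not dividing $\deg c_N(\mathcal F)$ this contradicts i). $\square$

The next lemma keeps the solutions away from the boundary.

**Lemma 7** *Let $y\notin M^\circ$ be a $C$-point over $U_i$, and let $\rho:P\to\mathrm{SL}_2(C)$ be general. Then $\mathrm{tr}\,\theta_\rho^2$ is not identically zero on the fibre $\mathcal C_{i,y}$.*

**Proof** Let $z$ be a parameter at a puncture, with local monodromy $\gamma$. On a punctured disc depending on $n$, the $P_n$-torsor is induced from the Kummer torsor of $z$. These identifications can be chosen compatibly as germs.

Take non-zero $d_j\to0$ in $C$, with compatible systems of roots. Pull the torsor back to the circle $Y=\{|w|=1\}$ by $z=d_jw$. For fixed $n$ and large $j$, the result is the Kummer torsor of $w$. We thus obtain a $P$-torsor on $Y\times S$, where $S$ is the perfectoid space attached to the profinite set $\mathbb N\cup\{\infty\}$.

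If $\mathrm{tr}\,\theta_\rho^2$ vanished for all $j$, it would vanish at $\infty$. There $V_\rho$ is an extension of the line bundles given by the eigenvalues $u^{\pm1}$ of $\rho(\gamma)$. By (c), $\mathrm{tr}\,\theta_\rho^2$ is a non-zero multiple of $(\log u)^2(dw/w)^2$. Since $\rho$ is general, $\log u\neq0$. $\square$

## 4 Characters and nilpotent Higgs fields

**Theorem 8** *Every continuous character $\chi:\Pi\to\mathbb C_p^*$ comes from a line bundle on a smooth projective curve of genus $g$ with good reduction over some $C$.*

**Proof** Put $\eta=\log\chi\in H$. By (c), we need a point $y\in M$ with good reduction such that $\eta\in W(y)$. We work in the compact Berkovich space of $M$. The points whose stable reduction lies in a given Zariski open subset of $\overline M_g\otimes\overline{\mathbb F}_p$ form a closed set. Therefore the set of $\eta$ for which $y$ exists is closed. We may thus assume that the values of $\eta$ on the $a_i,b_i$ are linearly independent over $\mathbb Q_p$.

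Let $V_0\subset\overline M_g\otimes\overline{\mathbb F}_p$ be the locus of $p$-rank zero. It is pure of dimension $2g-3$ [FG], and smooth curves are dense in it [AP, 3.2]. Moreover, $\lambda_g$ is a positive combination of its components [EG].

Embed $\overline M_g$ in a projective space over $\overline{\mathbb Z}_p$. Choose $2g-3$ hyperplanes whose reductions have no singular curve of $V_0$ in common. The top Chern number of $\mathbb E\oplus\mathcal O(1)^{2g-3}$ is positive. So Lemma 6 gives a point $y$ on all the hyperplanes with $\eta\in W(y)$. It suffices to show that the reduction of $y$ has $p$-rank zero.

Suppose not. We claim that $W(y)$ contains a primitive vector $\eta_0\in\mathrm{Hom}_c(\Pi,\mathbb Z_p)$. If $y\in M^\circ$, take a primitive class in $H^1(\mathcal X,\mathbb Z_p)$, where $\mathcal X$ is the stable model. Its image in $H^1((\mathcal C_y)_v,\mathcal O)$ comes from $H^1(\mathcal X,\mathcal O)$, so $\mathrm{HT}$ kills it. In general, $y$ is a limit of points of $M^\circ$ in the strictly analytic domain of positive $p$-rank. The claim then follows because the primitive vectors form a compact set.

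Since $W(y)$ is isotropic, $\eta\cup\eta_0=0$. This contradicts the choice of $\eta$. $\square$

**Theorem 9** *Let $\rho:\Pi\to\mathrm{SL}_2(\mathbb C_p)$ be general. Then there are a smooth projective curve $X$ over some $C$ and an isomorphism $\pi_1(X)\simeq\Pi$ for which $\theta_\rho$ is nilpotent.*

**Proof** Choose $P$ such that $\rho$ factors through it. The values of $\mathrm{tr}\,\theta_\rho^2$ along the $x_i$ form, locally on $M$, a section of $\bigoplus x_i^*\omega^2$. By Proposition 5 i), this bundle contains $f_*\omega^2$ as a subbundle. The section lies in the subbundle over $M^\circ$, hence everywhere. By the remark after Proposition 5, these local sections glue to a section $q$ of $f_*\omega^2$ which agrees with $\mathrm{tr}\,\theta_\rho^2$ on every $\mathcal C_i\times_{M_0}M$.

On $\overline{\mathcal M}_g$, the bundle $f_*\omega^2$ is the logarithmic cotangent bundle. Its top Chern number is $(-1)^N\chi(\mathcal M_g)$, and $\chi(\mathcal M_g)=B_{2g}/(4g(g-1))\ne0$ by [HZ]. So $q$ has a zero by Lemma 6, and this zero lies in $M^\circ$ by Lemma 7. There $\mathrm{tr}\,\theta_\rho=\mathrm{tr}\,\theta_\rho^2=0$. $\square$

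## 5 Representations coming from vector bundles

From now on $P$ is the pro-$p$ completion of $\Pi$. We first deform $\mathfrak X(1)$ to its tangent cone at the trivial representation. The variety
$$G=\{(\varepsilon,c)\in\mathbb A^1\times \mathrm{Mat}_2:\ \mathrm{tr}\,c+\varepsilon\det c=0\}$$
is smooth over $\mathbb A^1$. Its fibre at $0$ is $\mathfrak{sl}_2$, and $c\mapsto1+\varepsilon c$ identifies the other fibres with $\mathrm{SL}_2$. For $2g$ points $c(a_i),c(b_i)$ in the same fibre, write
$$\prod_i\,[1+\varepsilon c(a_i),\,1+\varepsilon c(b_i)]=1+\varepsilon^2\mu .$$
Then $\mu$ is a regular function, and $(\varepsilon^2,\mu)\in G$.

At $\varepsilon=0$ we regard $c$ as an element of $\mathfrak{sl}_2\otimes H$, and $\mu$ is the sum of the Lie brackets $[c(a_i),c(b_i)]$. The bracket $\Lambda^2\mathfrak{sl}_2\to\mathfrak{sl}_2$ is bijective. Hence $\mu=0$ means that the three components of $c$ span an isotropic subspace of $H$. Let $T_0$ be the variety of such $c$ for which this subspace has the maximal dimension $\min(g,3)$. These $c$ have trivial centralizer in $\mathfrak{sl}_2$. So $\{\mu=0\}$ is smooth over $\mathbb A^1$ along $T_0$, of relative dimension $6g-3$.

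Let $T$ be the open subspace
$$T=\big(\mathbb G_m\times\mathfrak X(1)\big)\cup T_0$$
of $\{\mu=0\}$. It carries the representation $\rho=1+\varepsilon c$ and the representation
$$\begin{pmatrix}1&c\\0&1+\varepsilon c\end{pmatrix}$$
of rank four. Both extend continuously to $P$. Let $\vartheta$ be the upper right block of the Higgs field of the second one. It is defined on the torsors over $\mathcal C_i\times_{M_0}M\times T$. As in Lemma 4, we have
$$\vartheta=\theta_\rho/\varepsilon\quad\text{for }\varepsilon\neq0,\qquad\qquad\vartheta=\mathrm{HT}(c)\quad\text{for }\varepsilon=0. \tag{1}$$
By the remark after Proposition 5, the second formula also holds on singular fibres, with the map of Proposition 5 v). The group $P$ acts on $\vartheta$ by conjugation through $\rho$.

Let $Z\subset M^\circ\times T$ be the set of $(y,t)$ for which $\vartheta$ vanishes on the whole curve $\mathcal C_y$. Smooth morphisms are open. Hence non-vanishing of $\vartheta$ on the fibre of some $\mathcal C_i$ is an open condition on $M\times T$. In particular, $Z$ is closed in $M^\circ\times T$.

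By (1), the part of $Z$ over $T_0$ is the pullback under $\pi_{\rm HT}$ of
$$I=\{(W,c)\in\mathrm{LG}\times T_0:\ c\in\mathfrak{sl}_2\otimes W\}.$$
The group $\mathrm{Sp}(H)\times\mathrm{GL}(\mathfrak{sl}_2)$ acts transitively on $I$ and on both factors. So $I$ is smooth over both factors, of codimension $(6g-3)-3g=N$. Let $I_c\subset\mathrm{LG}$ be its fibre over $c$.

**Lemma 10** *There is a point $t_0\in T_0(\mathbb C_p)$ such that $\pi_{\rm HT}^{-1}(I_{t_0})\subset M^\circ$.*

**Proof** Give $\mathrm{LG}$ its standard integral model, and consider the image of $M\setminus M^\circ$ in the special fibre. It is pro-constructible, so it contains the generic points of its closure.

The boundary of $M_0$ has dimension $N-1$, and the maps in the tower are finite. Hence the valuation at any point of $M\setminus M^\circ$ has a residue field of transcendence degree at most $N-1$ over $\overline{\mathbb F}_p$. The closure of the image therefore has dimension less than $N$.

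By Kleiman's theorem, this closure misses the variety of Lagrangians containing a general isotropic subspace of dimension $\min(g,3)$, which has codimension $N$. Lift such a subspace to an isotropic subspace of $H$, and choose $t_0$ spanning it. $\square$

Let $T^*\subset\mathbb G_m\times\mathfrak X(1)$ be the open subspace where $\rho$ is general. The following proposition is the main step.

**Proposition 11** *There is a polydisc neighbourhood $D$ of $t_0$ in $T$ such that $T'=T^*\cup D$ has the following properties.*

*i) The space $T'$ is smooth and connected, and $Z'=Z\cap(M\times T')$ is closed in $M\times T'$.*

*ii) After pullback to a $v$-cover of $M^\circ$ by affinoid perfectoid spaces $S$, the set $Z'$ is locally on $S\times T'$ the zero set of $N$ functions. Their differentials relative to $S\times\mathbb A^1$ are linearly independent.*

**Proof** i) The first assertion follows from Proposition 3. By Lemmas 7 and 10, the closure of $Z$ contains no point $(y,t)$ with $y\notin M^\circ$ and $t\in T^*\cup\{t_0\}$. Since $M$ is quasi-compact, the same holds for all $t$ in a small $D$.

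ii) Take $S$ strictly totally disconnected, so that étale covers and $P$-torsors over $S$ split. We shrink $S$ freely. The values of $\vartheta$ along sections of the torsor are analytic functions on $S\times T'$. We treat the points over $T^*$ and those over $t_0$. Since $\pi_{\rm HT}^{-1}(I_{t_0})$ is quasi-compact, this suffices after shrinking $D$.

*Points over $T^*$.* Choose a relative differential $\omega_0$ with simple zeros $p_1,\dots,p_{2g-2}$. On each geometric fibre $\mathrm{tr}\,\vartheta^2$ is a regular quadratic differential. The residue theorem gives
$$\sum_j\mathrm{Res}_{p_j}\frac{\mathrm{tr}\,\vartheta^2}{\omega_0}=0 .$$
The left side is a non-degenerate quadratic form over $\mathcal O(S)$, of rank $3(2g-2)=2N$, in the values $\vartheta(p_j)\in\mathfrak{sl}_2$. This form splits over $S$. In suitable linear coordinates, the values are therefore functions $u_1,v_1,\dots,u_N,v_N$ satisfying
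$$\sum_{k=1}^N u_kv_k=0\qquad\text{on }S\times T^*. \tag{2}$$
By Lemma 4 i), their common zero set is $Z$.

At a point of $Z$, the image of the differential of $(u,v)$ along $\varepsilon=\mathrm{const}$ has dimension $N$ by Lemma 4 ii). It is isotropic by (2). A maximal isotropic subspace is transverse to one of the maximal isotropic coordinate subspaces. So after interchanging some $u_k$ with $v_k$, the differentials $du_1,\dots,du_N$ are independent at this point, and hence on a neighbourhood.

At any point of this neighbourhood where $u=0$, differentiating (2) gives $\sum v_k\,du_k=0$, so that $v=0$. Thus $u=0$ defines $Z$ there.

*Points over $t_0$.* Let $(y,c)$ be any geometric point of $Z$ with $\varepsilon=0$, and put $X=\mathcal C_y$. Then $c\in\mathfrak{sl}_2\otimes H^1(X,\mathcal O)$. Define
$$K_{y,c}=\ker\Big([c,\,\cdot\,]:\mathfrak{sl}_2\otimes H^0(X,\omega)\to\mathfrak{sl}_2\otimes H^1(X,\omega)\Big).$$
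The map is surjective by Serre duality, since $c$ has trivial centralizer. Hence $\dim K_{y,c}=N$.

Consider a disc in $T_C$ through $c$ with parameter $\varepsilon$. Expand $\vartheta=\sum_k\vartheta_k\varepsilon^k$ along it, on the $P$-torsor over $X$. We claim that
$$\text{the first non-zero coefficient }\vartheta_k\text{ lies in }K_{y,c}. \tag{3}$$
Indeed, $\gamma\in P$ acts on $\vartheta$ by conjugation with $1+\varepsilon c(\gamma)+O(\varepsilon^2)$. Comparing coefficients gives
$$\gamma^*\vartheta_k=\vartheta_k,\qquad \gamma^*\vartheta_{k+1}-\vartheta_{k+1}=\pm[c(\gamma),\vartheta_k].$$
So $\vartheta_k$ descends to $X$, and $[c,\vartheta_k]$ vanishes in $\mathfrak{sl}_2\otimes H^1(X_v,\omega)$. As $H^1(X,\omega)$ injects into $H^1(X_v,\omega)$, the claim follows.

The tangent vectors to such discs span the tangent space of $T_C$. By (3), the image of $d\vartheta$ at $c$ is contained in $K_{y,c}$. By (1), the restriction of $d\vartheta$ to $T_0$ already has rank $N$. So both images equal $K_{y,c}$.

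Now fix $(y,t_0)\in Z$. Choose $N$ linear functionals $L=(L_1,\dots,L_N)$, given by matrix entries along sections over $S$, which are independent on $K_{y,t_0}$. Apply the implicit function theorem to $L(\vartheta)$. After shrinking $S$, its zero set $Z''$ in a suitable neighbourhood of $(y,t_0)$ is the product of $S$ with a polydisc on which $\varepsilon$ is a coordinate. We may assume that $L(\vartheta)$ is submersive relative to $S\times\mathbb A^1$ on this neighbourhood. It remains to show that $Z''\subset Z$.

The part of $Z$ with $\varepsilon=0$ is smooth over $S$, so after shrinking $S$ it meets every fibre of $Z''\cap\{\varepsilon=0\}$. In each of these polydiscs it is Zariski closed of full dimension. Hence $Z''\cap\{\varepsilon=0\}\subset Z$.

Let $(y',c)$ be a geometric point of $Z''\cap\{\varepsilon=0\}$. Since $L(\vartheta)$ is submersive, $L$ is injective on $K_{y',c}$. Along the $\varepsilon$-disc in $Z''$ through $(y',c)$, every coefficient of $\vartheta$ is killed by $L$. By (3), $\vartheta$ vanishes on this disc. These discs cover $Z''$. $\square$

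The local equations determine a global cohomology class.

**Lemma 12** *Let $Y$ be a smooth rigid space, and let $Z_1\subset M^\circ\times Y$ be closed. Suppose that, $v$-locally on $M^\circ$, it is locally defined by $N$ functions with independent relative differentials. Then there is a unique class*
$$[Z_1]\in H^{2N}_{Z_1}(M^\circ\times Y,\Lambda)$$
*which restricts to the cycle class of $(Z_1)_y\subset Y_C$ for every geometric point $y$ of $M^\circ$.*

**Proof** Over each member $S$ of the cover, $Z_1$ is smooth of codimension $N$ in the smooth $S$-space $S\times Y$ [FS, IV.4]. Let $i$ be its inclusion. For a smooth morphism of relative dimension $d$, the dualizing complex is locally $\Lambda[2d]$ and commutes with base change [Sch2, §§23–24]. Applying this to both spaces, we find that $Ri^!\Lambda$ is a local system of rank one in degree $2N$, whose formation commutes with base change in $S$.

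Hence cohomology with supports in $Z_1$ vanishes in degrees below $2N$. In degree $2N$ it satisfies descent, both for open covers and for $v$-covers of $S$, and its classes are determined by their restrictions to geometric fibres. Locally, the pullback of the class of the origin in $\mathbb A^N$ under the $N$ functions has the required restrictions. These local classes therefore glue and descend. $\square$

**Theorem 13** *Let $\rho:\Pi\to\mathrm{SL}_2(\mathbb C_p)$ be a general representation with pro-$p$ image. Then $\rho$ comes from a vector bundle on a smooth projective curve of genus $g$ over some complete algebraically closed extension of $\mathbb C_p$.*

**Proof** We may assume that $\rho\in\mathfrak X(1)$, so that $(1,\rho)\in T^*$. Proposition 11 and Lemma 12 give a class $[Z']$. Since $Z'$ is closed in $M\times T'$, excision turns it into a class on $M\times T'$ with supports in $Z'$. For $t\in T'(\mathbb C_p)$, let
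$$e(t)\in H^{2N}(M,\Lambda)$$
be its restriction to $M\times\{t\}$. If the fibre $Z_t$ is empty, then $e(t)=0$.

Over an affinoid $A\subset T'$, the class comes from $M_n\times A$ for some $n$. The higher direct images of $\Lambda$ under $M_n\times A\to A$ are constant sheaves. As $T'$ is connected, $e(t)$ is independent of $t$.

We compute it at $t_0$. By Proposition 11 ii), the restriction of $[Z']$ to $M^\circ\times(D\cap T_0)$ has the property which characterizes the class in Lemma 12. So does the pullback of $[I]$, because $I$ is smooth over $\mathrm{LG}$. Hence the two classes agree. Since $I$ is also smooth over $T_0$, we get
$$e(t_0)=\pi_{\rm HT}^*[I_{t_0}].$$

The Lagrangians containing a given non-zero vector are the zeros of a transverse section of $Q$. They form a Lagrangian Grassmannian of rank $g-1$, on which $Q$ differs from the new universal quotient by a trivial line bundle. Repeating this $\min(g,3)$ times gives $[I_{t_0}]=c_g(Q)c_{g-1}(Q)c_{g-2}(Q)$. By Lemma 6,
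$$e(t_0)=\lambda_g\lambda_{g-1}\lambda_{g-2}.$$
Faber's formula, proved in [FP, Theorem 4], together with Mumford's relation $\lambda_{g-1}^2=2\lambda_g\lambda_{g-2}$, gives
$$\int_{\overline{\mathcal M}_g}\lambda_g\lambda_{g-1}\lambda_{g-2}=\frac1{2(2g-2)!}\cdot\frac{|B_{2g-2}|}{2g-2}\cdot\frac{|B_{2g}|}{2g}\neq0 .$$
For large $\ell$, Lemma 6 therefore shows that $e(t_0)\neq0$. Thus $Z_t$ is non-empty for $t=(1,\rho)$. At a geometric point $y$ of $Z_t$, the curve $\mathcal C_y$ is smooth and $\theta_\rho=0$. $\square$

**Corollary 14** *Let $\rho:\Pi\to\mathrm{SL}_2(\mathbb C_p)$ be any continuous representation with pro-$p$ image. Then $\rho$ is a uniform limit of representations which come from vector bundles on curves $X_{\mathbb C_p}$, where $X$ runs through the smooth projective curves of genus $g$ over $\overline{\mathbb Q}_p$.*

**Proof** By Proposition 3 we may assume that $\rho\in\mathfrak X(1)$ is general. Let $A\subset T^*$ be a small affinoid neighbourhood of $(1,\rho)$. The set $Z\cap(M^\circ\times A)$ is non-empty by Theorem 13. By Proposition 11 its projection to $M^\circ$ is $v$-locally smooth, so it has open image.

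This image contains a $\mathbb C_p$-point $y$ lying over a $\overline{\mathbb Q}_p$-point of $M_0$. The fibre $Z_y\cap A$ is a non-empty rigid space over $\mathbb C_p$, so it has a $\mathbb C_p$-point. The corresponding representation comes from a vector bundle on $\mathcal C_y$. It is close to $\rho$ on the generators, and hence uniformly on $\Pi$, because both representations have integral entries. $\square$

## References

[AP] J. Achter, R. Pries, Monodromy of the $p$-rank strata of the moduli space of curves. Int. Math. Res. Not. (2008).

[CDHL] G. Calsamiglia, B. Deroin, V. Heu, F. Loray, The Riemann–Hilbert mapping for $\mathfrak{sl}_2$-systems over genus two curves. Bull. Soc. Math. France 147 (2019).

[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, Analytic pro-$p$ groups, 2nd ed. Cambridge, 1999.

[dJ] A. J. de Jong, Crystalline Dieudonné module theory via formal and rigid geometry. Publ. Math. IHÉS 82 (1995).

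[DK] C. Deninger, D. Kamlesh, A remark on the vanishing of Higgs fields in the $p$-adic Simpson correspondence. arXiv:2508.13685.

[DW1] C. Deninger, A. Werner, Line bundles and $p$-adic characters. Progr. Math. 239 (2005).

[DW2] C. Deninger, A. Werner, Vector bundles on $p$-adic curves and parallel transport. Ann. Sci. École Norm. Sup. 38 (2005).

[EG] T. Ekedahl, G. van der Geer, Cycle classes of the E-O stratification on the moduli of abelian varieties. Progr. Math. 269 (2009).

[Fa] G. Faltings, A $p$-adic Simpson correspondence. Adv. Math. 198 (2005).

[FG] C. Faber, G. van der Geer, Complete subvarieties of moduli spaces and the Prym map. J. reine angew. Math. 573 (2004).

[FP] C. Faber, R. Pandharipande, Hodge integrals and Gromov–Witten theory. Invent. Math. 139 (2000).

[FS] L. Fargues, P. Scholze, Geometrization of the local Langlands correspondence. arXiv:2102.13459.

[GKM] D. Gallo, M. Kapovich, A. Marden, The monodromy groups of Schwarzian equations on closed Riemann surfaces. Ann. of Math. 151 (2000).

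[Ha] O. Haupt, Ein Satz über die Abelschen Integrale 1. Gattung. Math. Z. 6 (1920).

[He1] B. Heuer, Line bundles on rigid spaces in the $v$-topology. Forum Math. Sigma 10 (2022).

[He2] B. Heuer, A $p$-adic Simpson correspondence for smooth proper rigid varieties. Invent. Math. 240 (2025).

[HX] B. Heuer, D. Xu, $p$-adic non-abelian Hodge theory for curves via moduli stacks. arXiv:2402.01365.

[HZ] J. Harer, D. Zagier, The Euler characteristic of the moduli space of curves. Invent. Math. 85 (1986).

[PS] V. Pilloni, B. Stroh, Cohomologie cohérente et représentations galoisiennes. Ann. Math. Québec 40 (2016).

[RBC] A. Rapinchuk, V. Benyash-Krivets, V. Chernousov, Representation varieties of the fundamental groups of compact orientable surfaces. Israel J. Math. 93 (1996).

[RC] J. E. Rodríguez Camargo, Geometric Sen theory over rigid spaces. arXiv:2205.02016.

[Sch1] P. Scholze, On torsion in the cohomology of locally symmetric varieties. Ann. of Math. 182 (2015).

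[Sch2] P. Scholze, Étale cohomology of diamonds. arXiv:1709.07343.

[Xu1] D. Xu, Transport parallèle et correspondance de Simpson $p$-adique. arXiv:1601.00885.

[Xu2] D. Xu, Parallel transport for Higgs bundles over $p$-adic curves. arXiv:2201.06697.

[XZ] D. Xu, X. Zhu, $p$-adic representations for rank-two nilpotent Higgs bundles. arXiv:2611.39643.
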